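\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,fullpage}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Qbar}{\overline{\Q}}
\newcommand{\sE}{\mathscr{E}}
\newcommand{\sF}{\mathscr{F}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Ht}{ht}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\den}{den}
\DeclareMathOperator{\vol}{vol}

\title{Counting rational points in families of bielliptic curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove an asymptotic formula, with a power saving, for the total number of rational points on the genus-$3$ curves $y^4+p_2xy^2+p_6y^2=x^3+p_8x+p_{12}$ whose Prym surfaces were studied by Laga. The curves are ordered by height, and the height of the points is unrestricted. Of the roughly $16X^{28}$ curves of height less than $X$, the number having a rational point other than the point at infinity is asymptotic to an explicit constant times $X^{23}$. In particular $100\%$ of them have exactly one rational point. We prove the analogous formula for a family of bielliptic curves of every genus $g\geq 3$. The results are unconditional.

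The proof uses the filtration on the $2$-torsion of a bielliptic Jacobian, the second moment of $2$-Selmer groups of elliptic curves, a Vojta inequality for many points and estimates for squares in arithmetic progressions.
\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Context}

In a family of curves of genus at least $2$ over $\Q$, almost every member is expected to have no rational points apart from the marked ones. For hyperelliptic curves with a rational Weierstrass point this was suggested by Bhargava and Gross \cite{BhG}. A finer expectation is that the unmarked points in the whole family can be counted asymptotically, and that the small ones give the main term. Conjectures of this kind were made by Granville \cite{Gra} for quadratic twists and by Stoll \cite{Sto} for curves of genus $2$. The obstacle is that Faltings' theorem gives no bound for the height of a point, so that every curve in the family might have one enormous point.

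The main approach to the first expectation has been to bound Selmer groups on average and then apply descent or Chabauty's method \cite{Bha,PS,LagE6}. It treats a positive proportion of the curves. For hyperelliptic curves the proportion tends to $1$ with the genus, but it is less than $1$ in each fixed genus.

Laga \cite{Lag} studied the family of bielliptic genus-$3$ curves attached to the root system $F_4$. He showed that the Selmer group of the $(1,2)$-polarization of their Prym surfaces has average size $3$, and that the $2$-Selmer group has average size at most $5$. Here we establish both of the above expectations for his family, and for an analogue of it in every higher genus. We know of no earlier unconditional asymptotic formula of this kind for a non-isotrivial family in which the points counted are Zariski dense in the total space.

\subsection{Statement of results}

Following \cite{Lag}, write $\sE$ for the set of $b=(p_2,p_6,p_8,p_{12})\in\Z^4$ for which the projective plane quartic
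\begin{equation}\label{eq:F4}
C_b\colon\quad y^4+p_2xy^2+p_6y^2=x^3+p_8x+p_{12}
\end{equation}
is smooth, and put $\Ht(b)=\max|p_i|^{1/i}$. There are $(16+o(1))X^{28}$ elements of height less than $X$. Each $C_b$ has one point at infinity, which is rational. Let $\Omega$ be the volume of the set of $(x,y,p_2,p_6,p_8)\in\R^2\times(-1,1)^3$ with $|y^4+p_2xy^2+p_6y^2-x^3-p_8x|<1$. It is positive and finite.

\begin{theorem}\label{thm:A}
For every $\eps>0$,
\[
\sum_{b\in\sE,\ \Ht(b)<X}\bigl(\#C_b(\Q)-1\bigr)=\frac{\zeta(5)}{\zeta(6)}\,\Omega\,X^{23}+O\bigl(X^{23-1/7+\eps}\bigr).
\]
\end{theorem}

Now let $g\geq3$ and $n=2g-3$. On an elliptic curve $y^2=x^3+Ax+B$ put $\mu_{2i}=x^i$ and $\mu_{2i+3}=x^iy$ for $i\geq 0$, so that $\mu_j$ has a pole of order $j$ at the origin. Let $\sF_g$ be the set of $b=(A,B,c_0,c_2,c_3,\dots,c_{n-1})\in\Z^{2g-2}$ such that $4A^3+27B^2\neq0$ and $\phi_b=\mu_n+\sum c_j\mu_j$ has simple zeros. The equations
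\begin{equation}\label{eq:Fg}
C_b\colon\quad y^2=x^3+Ax+B,\qquad z^2=\phi_b(x,y)
\end{equation}
define a curve of genus $g$, whose smooth projective model has one point at infinity. Let $\Ht(b)$ be the maximum of $|A|^{1/8}$, $|B|^{1/12}$ and the $|c_j|^{1/(2n-2j)}$. Put
\[
W=(n-1)(n-2),\qquad e=18+n+W=4g^2-16g+35 .
\]
The number of $b\in\sF_g$ of height less than $X$ is asymptotic to $2^{2g-2}X^{e+2g-1}$. The equations \eqref{eq:Fg} express $B$ and $c_0$ in terms of $(x,y,z,A,c_2,\dots,c_{n-1})$. Let $\Omega_g$ be the volume of the region $\Ht(b)<1$ in these real coordinates.

\begin{theorem}\label{thm:B}
For every $g\geq3$ and $\eps>0$, we have $0<\Omega_g<\infty$ and
\[
\sum_{b\in\sF_g,\ \Ht(b)<X}\bigl(\#C_b(\Q)-1\bigr)=\frac{\zeta(2g-1)}{\zeta(2g)}\,\Omega_g\,X^{e}+O\bigl(X^{e-1/7+\eps}\bigr).
\]
\end{theorem}

We can also count curves instead of points.

\begin{theorem}\label{thm:C}
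Consider one of the families $\sE$ and $\sF_g$, and write $\gamma X^e$ for the corresponding main term above. For some $\delta>0$, the number of curves of height less than $X$ with more than one rational point is $\frac12\gamma X^e+O(X^{e-\delta})$. All but $O(X^{e-\delta})$ of these have exactly three rational points.
\end{theorem}

Thus $100\%$ of the curves have exactly one rational point, and the proportion of exceptions is asymptotic to a constant times $X^{-(2g-1)}$.

\subsection{Methods}

The family $\sE$ embeds in $\sF_3$, so we describe the argument for $\sF_g$. Small points are counted by the geometry of numbers. Nearly all the work goes into showing that large points are rare.

A rational point of $C_b$ maps to a point $R$ of $E\colon y^2=x^3+Ax+B$. Since the cover is branched at the origin, $R$ has square denominator. This condition does not involve $\phi_b$, and only finitely many points of $E(\Q)$ satisfy it, as Everest, Reynolds and Stevens \cite{ERS} showed (compare Darmon and Granville \cite{DG}). Hence a single finite list of candidates serves all the covers of $E$.

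We prove that the average length of the list is $O(X^\eps)$. The candidates lift to auxiliary genus-$3$ curves, for which the filtration of the $2$-torsion of the Jacobian used in \cite[\S3]{Lag} has three graded pieces isomorphic to $E[2]$. This bounds the length essentially by $(\#\Sel_2E)^2$, whose average is bounded by a theorem of Bhargava, Shankar and Swaminathan \cite{BSS}. Alp\"oge \cite{Alp} combined gap principles with Selmer averages in a similar way. The numerical constants matter: we need a genus-$3$ curve of rank $r$ to have $O(2^{r/3})$ points, whereas the bound of Yu, Yuan and Zhou \cite{YYZ} is about $1.72^r$. Their treatment of small and medium points is strong enough. For large points we run Bombieri's version \cite{Bom} of Vojta's method, in a family as in \cite{dD} and on a high power of the curve as in \cite{Fal}. The auxiliary section comes from Demailly's Morse inequalities.

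Next we fix $R$ and vary the constant term of $\phi_b$, which means counting squares in an arithmetic progression. In genus $3$ the bound $N^{3/5+\eps}$ of Bombieri and Zannier \cite{BZ} for a progression of length $N$ is too weak, and even the order $N^{1/2}$ conjectured by Rudin would be. Our progressions have a very large sixth power as common difference. Building on the methods of \cite{BGP,BZ}, we use this to reach the exponent $3/7$. We also show that few points $R$ give rise to two progressions that are both rich in squares.

\begin{remark}
The proof gives no height bound for the points of an individual curve, and it uses neither the $abc$ conjecture nor Vojta's conjecture. It does depend on the map to an elliptic curve. It therefore does not settle the corresponding questions for general hyperelliptic curves.
\end{remark}

\subsection{Organization}

The bound for genus-$3$ curves is proved in \S\ref{sec:mordell} and applied to points with square denominator in \S\ref{sec:den}. Squares in progressions are the subject of \S\ref{sec:squares}. We estimate the large points of our families in \S\ref{sec:large} and count the small ones in \S\ref{sec:small}. The main theorems are deduced in \S\ref{sec:main}.

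\subsection{Notation}

The letter $\eps$ denotes an arbitrarily small positive number, which may change from line to line. Implied constants depend only on $g$ and $\eps$ unless we say otherwise. We write $h$ for the absolute logarithmic Weil height and $\omega(m)$ for the number of primes dividing $m$. We often use that $c^{\omega(m)}\ll_c|m|^\eps$. Denominators are always taken in lowest terms. If $P\neq O$ is a rational point on an integral Weierstrass equation, then $x(P)$ and $y(P)$ have denominators $\den(P)^2$ and $\den(P)^3$ for a positive integer $\den(P)$.

\section{Rational points on curves of genus 3}\label{sec:mordell}

The goal of this section is Proposition \ref{prop:mordell}.

\subsection{A Vojta inequality for many points}

Fix $g\geq2$. By noetherian induction there is a family of smooth projective genus-$g$ curves $C_s$, with Jacobians $J_s$, over a finite disjoint union $S$ of affine $\Qbar$-varieties, such that $S\to M_g$ is surjective and quasi-finite and the following data vary algebraically with $s$.
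\begin{itemize}
\item A divisor class $\alpha$ such that $(2g-2)\alpha$ is the canonical class $K$. It defines an embedding $j\colon C_s\to J_s$, $x\mapsto x-\alpha$, and a symmetric theta divisor $\theta$ with $j^*\theta=g\alpha$.
\item An embedding $J_s\subset\PP^l$ by $|4\theta|$.
\item A finite map $\xi\colon C_s\to\PP^1$ with $\xi^*\mathcal O(1)\simeq K$, and a function $\eta$ which is integral over $\Qbar[\xi]$ and generates the function field over $\Qbar(\xi)$. The coefficients of its minimal polynomial $G(\xi,\eta)$ are regular on $S$.
\end{itemize}
Embed $S$ in an affine space and put $h_s=\max(1,h(s))$. Let $|\cdot|^2$ be the N\'eron--Tate height attached to $2\theta$. We view points of $C_s$ as vectors in $J_s(\Qbar)\otimes\R$ by means of $j$. The theorem of Silverman and Tate \cite{Sil} and the height machine give, uniformly in $s$,
\begin{equation}\label{eq:heights}
h(y)=2|y|^2+O(h_s)\quad(y\in J_s),\qquad h(\xi(x))=(1-1/g)|x|^2+O(h_s)\quad(x\in C_s).
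\end{equation}

\begin{proposition}\label{prop:vojta}
For every $\lambda_0>1/g$ there are $m$ and $c$ with the following property. If $s\in S(\Qbar)$ and $x_1,\dots,x_m\in C_s(\Qbar)$ satisfy $|x_1|^2\geq ch_s$ and $|x_{i+1}|\geq c|x_i|$, then
\[
\Bigl|\sum_{i=1}^m\frac{x_i}{|x_i|}\Bigr|^2<\lambda_0m^2 .
\]
\end{proposition}

\begin{proof}
Write $C=C_s$ and fix a rational number $\lambda$ with $1/g<\lambda<\lambda_0$. Let $a_1\geq\dots\geq a_m$ be positive integers such that the numbers $d_i=2\lambda ma_i^2/(1-1/g)$ are integers. Define $\sigma\colon C^m\to J_s$ by $\sigma(y)=\sum a_ij(y_i)$, and let $t_0,\dots,t_l$ be the pullbacks under $\sigma$ of the homogeneous coordinates. Write $\xi_i,\eta_i$ for the functions $\xi,\eta$ on the $i$th factor, and put
\[
\mathcal A=\bigotimes_i\xi_i^*\mathcal O(d_i),\qquad \mathcal L=\mathcal A\otimes\sigma^*\mathcal O(-1).
\]

\emph{Step 1: $\mathcal L$ has many sections.} We work over $\mathbb C$. Let $\kappa$ be the translation-invariant K\"ahler form on $J_s$ representing $\mathcal O(1)$. Comparing degrees, we see that $\mathcal A$ has a metric with curvature $\lambda m\sum a_i^2\,\mathrm{pr}_i^*j^*\kappa$. Give $\sigma^*\mathcal O(1)$ a metric with curvature $\sigma^*\kappa$.

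At $y\in C^m$, let $v_i\in\mathrm{Lie}\,J_s=\mathbb C^g$ be a unit vector tangent to $j(C)$ at $j(y_i)$. In suitable coordinates $u_i$ on the tangent space, the curvature forms of $\mathcal A$ and $\mathcal L$ are $\lambda m\sum|u_i|^2$ and $\lambda m\sum|u_i|^2-|\sum u_iv_i|^2$. For $m\geq g$, the eigenvalues of the second relative to the first are therefore $1$, repeated $m-g$ times, and the eigenvalues of $I-H/\lambda$, where $H=\frac1m\sum v_iv_i^*$. Demailly's inequality \cite{Dem} states that
\[
h^0(\mathcal L^k)\geq\frac{k^m}{m!}\int_Uc_1(\mathcal L)^m-o(k^m),
\]
where $U$ is the set on which the curvature is nondegenerate and has at most one negative eigenvalue. If $\mu$ is the probability measure proportional to $j^*\kappa$, we obtain
\begin{equation}\label{eq:morse}
\liminf_{k\to\infty}\frac{h^0(\mathcal L^k)}{h^0(\mathcal A^k)}\geq\int_U\det(I-H/\lambda)\,d\mu^m .
\end{equation}
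The right-hand side does not depend on the $a_i$. Under $\mu^m$ the matrices $v_iv_i^*$ are independent, and Riemann's bilinear relations show that each has mean $I/g$. So the squared Hilbert--Schmidt norm of $H-I/g$ has mean at most $1/m$. Moreover $|\det(I-H/\lambda)|\leq g^g$ everywhere. By Chebyshev's inequality, the integral in \eqref{eq:morse} tends to $(1-1/(g\lambda))^g>0$ as $m\to\infty$, uniformly in $s$. Fix $m$ so that it always exceeds half this limit.

From now on implied constants may depend on $S,\lambda,m$, but not on $s$, $c$ or the $a_i$. The integer $k$ is large in terms of everything else.

\emph{Step 2: a section of small height.} Let $V$ be the space of functions with basis the monomials $\prod\xi_i^{\alpha_i}\eta_i^{\beta_i}$, where $0\leq\alpha_i\leq kd_i$ and $0\leq\beta_i<2g-2$. We regard sections of $\mathcal A^k$ as functions with poles along the divisors $\xi_i=\infty$. Then $V\cap H^0(\mathcal A^k)$ has codimension $o(k^m)$ in each of the two spaces. Let $V'\subset V^{l+1}$ be the space of tuples $F=(F_0,\dots,F_l)$ with $F_pt_q^k=F_qt_p^k$ for all $p,q$. It contains $(ft_0^k,\dots,ft_l^k)$ for all $f$ in a subspace of $H^0(\mathcal L^k)$ of codimension $o(k^m)$. Hence $\dim V'\gg\dim V$.

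The points $y\in C^m$ for which every $\xi(y_i)$ is a root of unity are Zariski dense. So $V'$ is cut out by the linear forms $F_p(y)t_q(y)^k-F_q(y)t_p(y)^k$ at such points, and at most $(l+1)\dim V$ of these forms are needed. By \eqref{eq:heights} we have $|y_i|^2\ll h_s$ and $h(\sigma(y))\ll a_1^2h_s$. Each form thus has height $O(ka_1^2h_s)$, and the subspace $V'$ has height $O(ka_1^2h_s\dim V)$. It is defined over a number field independent of $k$. By the Siegel lemma of Bombieri and Vaaler \cite[\S2.9]{BG}, it contains a nonzero vector whose height exceeds $h(V')/\dim V'$ by at most a constant depending on that field. We obtain $0\neq F\in V'$ with
\begin{equation}\label{eq:siegel}
h(F)\ll ka_1^2h_s .
\end{equation}

\emph{Step 3: Roth's lemma.} Let $x=(x_i)$ be as in the statement. Let $M$ be large and choose $a_i=M/|x_i|+O(1)$. If $c$ is large, then
\[
d_ih(\xi(x_i))\asymp M^2,\qquad a_1^2h_s\ll M^2/c,\qquad d_{i+1}/d_i\ll c^{-2}.
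\]
The roots of the discriminant of $G$ with respect to $\eta$ have height $O(h_s)$. So $\xi(x_i)$ is finite and is not such a root, and the $\xi_i$ are local coordinates at every point above $\xi(x)=(\xi(x_i))_i$.

We may assume that $t_0(x)\neq0$. Then $F_p=F_0\cdot(t_p/t_0)^k$ for all $p$, so $F_0\neq0$. The norm of $F_0$ is a nonzero polynomial $P(\xi_1,\dots,\xi_m)$. Its partial degrees are at most $D_i=2(2g-2)^mkd_i$, and its height is $O(ka_1^2h_s)$.

Roth's lemma \cite[Lemma 6.3.7]{BG} says the following. If $0<\rho\leq1/2$, $D_{i+1}/D_i\leq\rho$ and $h(P)+4mD_1\leq\rho\min_iD_ih(\xi(x_i))$, then $\partial^\nu P(\xi(x))\neq0$ for some multi-index $\nu$ with $\sum\nu_i/D_i\leq2m\rho^{1/2^{m-1}}$. Here $\partial^\nu$ is the divided derivative. The lemma applies with $\rho\ll1/c$. Since $F_0$ divides $P$ in the local ring at $x$, there is a $\nu$ with $\partial^\nu F_0(x)\neq0$ and $\nu_i\leq\eps_ckd_i$, where $\eps_c\to0$ as $c\to\infty$. Choose such a $\nu$ that is minimal for the componentwise order. By the Leibniz rule,
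\begin{equation}\label{eq:leibniz}
(\partial^\nu F_0(x):\dots:\partial^\nu F_l(x))=(t_0(x)^k:\dots:t_l(x)^k).
\end{equation}

\emph{Step 4: comparing heights.} The local Eisenstein theorem \cite[\S11.4]{BG} gives numbers $R_{i,v}\geq1$, one for each place $v$, such that the $r$th Taylor coefficient of $\eta^\beta$ at $x_i$, for $\beta<2g-2$, has $v$-adic absolute value at most $R_{i,v}^{r+1}$. The normalized sum over $v$ of $\log R_{i,v}$ is $O(h(\xi(x_i))+h_s)$. Therefore
\[
|\partial^\nu F_p(x)|_v\leq B_v^{kd_1}\,|F|_v\prod_i\max(1,|\xi(x_i)|_v)^{kd_i}R_{i,v}^{\nu_i+1},
\]
where $B_v=1$ at finite places and $B_v=O(1)$ at infinite places. Take logarithms, sum over $v$ and divide by $k$. By \eqref{eq:siegel} and \eqref{eq:leibniz},
\[
h(\sigma(x))\leq\sum_id_ih(\xi(x_i))+O\bigl((\eps_c+1/c)M^2\bigr).
\]
By \eqref{eq:heights} this gives $|\sum a_ix_i|^2\leq\lambda m\sum a_i^2|x_i|^2+O((\eps_c+1/c)M^2)$. Divide by $M^2$ and let $M\to\infty$. The proposition follows once $c$ is large enough.
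\end{proof}

\subsection{The dependence on the rank}

We now take $g=3$. For the remaining points we use the following result.

\begin{theorem}[Yu--Yuan--Zhou, Yuan]\label{thm:YYZ}
There are absolute constants $c_1,c_2>0$ such that every genus-$3$ curve $Y/\Q$, with Jacobian $J$ and stable Faltings height $h_{\mathrm{Fal}}$, has the following properties.
\begin{enumerate}
\item At most $c_2$ points $x\in Y(\Qbar)$ satisfy $|x|^2\leq c_1\max(1,h_{\mathrm{Fal}})$.
\item If $0\neq u\in J(\Qbar)\otimes\R$, then at most $c_2$ points $x\in Y(\Qbar)$ satisfy both $|u|\leq|x|\leq\frac32|u|$ and $\cos\angle(x,u)\geq\frac35$.
\end{enumerate}
\end{theorem}

Both parts are cases of \cite[Theorem 1.11]{YYZ}. The first is stated there in terms of the admissible volume $\bar\omega_a^2$, which is $\gg\max(1,h_{\mathrm{Fal}})$ by \cite{Yua}. The second is stated for a ratio $\kappa$ and an angle $\vartheta$ with $g\cos^2\vartheta>(\kappa+1)^2/(4\kappa)+(3.2\cdot10^{11}g^{11/3})^{-1}$. In our case the first two quantities are $27/25$ and $25/24$.

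\begin{proposition}\label{prop:mordell}
If $Y/\Q$ has genus $3$ and $r=\rk J(\Q)$, then $\#Y(\Q)\ll2^{r/3}$, with an absolute implied constant.
\end{proposition}

\begin{proof}
Choose $s$ with $Y_{\Qbar}\simeq C_s$. The map from $S$ to the moduli space of principally polarized abelian threefolds is quasi-finite. The comparison of moduli heights with the Faltings height \cite{Paz} therefore gives $h_s\ll\max(1,h_{\mathrm{Fal}})$. Discard the points in Theorem \ref{thm:YYZ}(1). We may then assume that $r\geq1$.

Let $u\in J(\Q)\otimes\R$ be a unit vector, and consider the remaining points in the cone $\cos\angle(x,u)\geq3/5$. Apply Proposition \ref{prop:vojta} with $\lambda_0=9/25>1/3$. Any $m$ unit vectors in the cone have a sum of length at least $3m/5$. So the points with $|x|^2\geq ch_s$ have norms in at most $m-1$ intervals of the form $[T,cT]$. The norms of the other points lie in one interval whose endpoints have bounded ratio. By Theorem \ref{thm:YYZ}(2), the cone contains $O(1)$ points.

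Now average over $u$. The cone occupies a proportion $\gg r^{-1/2}(4/5)^r$ of the unit sphere. Hence $\#Y(\Q)\ll r^{1/2}(5/4)^r$, and $(5/4)^3<2$.
\end{proof}

\section{Points with square denominator}\label{sec:den}

For integers $A,B$ with $\Delta=4A^3+27B^2\neq0$, let $\mathcal S(A,B)$ be the set of rational points $R\neq O$ of $E\colon y^2=x^3+Ax+B$ for which $\den(R)$ is a square. In this section we bound its average size. We first recall the filtration on the $2$-torsion of a bielliptic Jacobian; see \cite{Mum} and \cite[\S\S3.2--3.4]{Lag}.

\begin{lemma}\label{lem:filtration}
Let $\pi\colon Y\to E$ be a double cover over $\Q$ whose branch locus is a coset of $E[2]$, and let $J$ be the Jacobian of $Y$. Then the Galois module $J[2]$ has a filtration with three graded pieces, each isomorphic to $E[2]$.
\end{lemma}

\begin{proof}
The curve $Y$ has genus $3$; let $\tau$ be the covering involution. As $\pi$ is ramified, $\pi^*$ is injective, and dually $\pi_*\colon J[2]\to E[2]$ is surjective. Since $\pi^*\pi_*=1+\tau$, its kernel is $J[2]^\tau$. This group has order $16$ and contains $\pi^*E[2]$.

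The involution $\tau$ lifts to an involution of any line bundle in $J[2]^\tau$, uniquely up to sign. The ramification points at which the lift acts by $-1$ form a set of even cardinality, well defined up to complement. It is trivial exactly when the bundle is a pullback. So $J[2]^\tau/\pi^*E[2]$, which has order $4$, embeds in the group of even subsets of the branch locus modulo complement. The map $\{P,P'\}\mapsto P-P'$ identifies this group with $E[2]$.
\end{proof}

\begin{theorem}\label{thm:den}
We have $\#\mathcal S(A,B)\ll|\Delta|^\eps(\#\Sel_2E)^2$. Consequently
\[
\sum_{|A|<X^8,\ |B|<X^{12},\ \Delta\neq0}\#\mathcal S(A,B)\ll X^{20+\eps}.
\]
\end{theorem}

\begin{proof}
Let $\Lambda=\Z[1/2\Delta]$, over which $E$ is an abelian scheme. Let $\Sigma$ consist of the infinite place and the primes dividing $2\Delta$. Let $Q$ run through representatives of $E(\Q)/2E(\Q)$; there are at most $\#\Sel_2E$ of them. Put $\psi(P)=2P+Q$.

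The four points of $\psi^{-1}(O)$ have sum $-2Q$. So there is a function $f_Q$ with divisor $\psi^*(O)-2(O)-2(-Q)$. As $\Lambda$ is a principal ideal domain, we can scale $f_Q$ so that this is also its divisor on the scheme $E_\Lambda$.

Suppose that $R=\psi(P)\in\mathcal S(A,B)$, where $P\in E(\Q)$ and $P\neq O,-Q$. For $p\notin\Sigma$ the intersection number of $R$ and $O$ at $p$ is $v_p(\den R)$, which is even. Hence $v_p(f_Q(P))$ is even. Thus $P$ lifts to a rational point on one of the $2^{\#\Sigma}$ curves
\[
Y\colon\ \beta z^2=f_Q,\qquad \beta\in\Lambda^\times/\Lambda^{\times2}.
\]
The branch locus $\psi^{-1}(O)$ is \'etale over $\Lambda$, so $Y$ has good reduction outside $\Sigma$. Let $G_\Sigma$ be the Galois group of the maximal extension of $\Q$ unramified outside $\Sigma$. By Lemma \ref{lem:filtration},
\[
\rk J(\Q)\leq\dim H^1(G_\Sigma,J[2])\leq3\dim H^1(G_\Sigma,E[2])\leq3\dim\Sel_2E+O(\#\Sigma).
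\]
The last step holds because $\Sel_2E$ is cut out by one condition of bounded codimension at each place of $\Sigma$. Proposition \ref{prop:mordell} now gives $\#Y(\Q)\ll|\Delta|^\eps\,\#\Sel_2E$. Summing over $Q$ and $\beta$ proves the first claim.

By \cite[Theorem 1.1]{BSS}, the average of $(\#\Sel_2E)^2$ over all elliptic curves ordered by height is at most $15$. The pairs $(A,B)=(u^4A',u^6B')$ with $(A',B')$ minimal therefore contribute $O(X^{20+\eps}u^{-10})$. Summing over $u\geq1$ proves the second claim.
\end{proof}

\section{Squares with small differences}\label{sec:squares}

Throughout this section $N\geq2$, and $C_0$ is a sufficiently large absolute constant. A \emph{cluster with denominator $q$} is a set $\cZ$ of nonnegative rational numbers, each with denominator $q$, such that $z^2-z'^2\in\Z\cap[-N,N]$ for all $z,z'\in\cZ$. If $m/q$ and $m'/q$ are distinct elements, then $m+m'\leq|m^2-m'^2|\leq Nq^2$.

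\subsection{Prescribed differences}

We start with a form of the repulsion between congruent points used in \cite{BZ,HV}.

\begin{lemma}\label{lem:repulsion}
There is an absolute constant $c$ with the following property. Let $E$ be an elliptic curve given by an integral Weierstrass equation with coefficients bounded by $H\geq2$, and let $q\geq H^c$ be an integer. Then at most $c^{1+\rk E(\Q)}$ rational points $P\neq O$ satisfy $h(x(P))\leq5\log q$ and $\gcd(\den P,q)\geq q^{1/8}$.
\end{lemma}

\begin{proof}
Normalize the canonical height so that $\hat h=h\circ x+O(\log H)$. The points in question have $\hat h\leq6\log q$. Given nine of them, put $q_i=\gcd(\den P_i,q)$. Then $q^{9/8}\leq\prod q_i\leq q\prod_{i<j}\gcd(q_i,q_j)$, so $\gcd(q_i,q_j)\geq q^{1/288}$ for some $i\neq j$. This number divides $\den(P_i-P_j)$, because the points reducing to $O$ modulo a prime power form a group. Hence $\hat h(P_i-P_j)\geq(\log q)/200$.

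The ball $\hat h\leq6\log q$ in $E(\Q)\otimes\R$ is covered by $O(1)^{\rk E(\Q)}$ sets of squared diameter less than $(\log q)/200$. At most eight of our points map to each of them.
\end{proof}

\begin{lemma}\label{lem:patterns}
Let the $d_i$ below be distinct nonzero integers in $[-N,N]$.
\begin{enumerate}
\item There are $O(N^\eps)$ numbers $z\in\Q$ such that $z^2+d_1$, $z^2+d_2$ and $z^2+d_3$ are squares.
\item If $q\geq N^{C_0}$, there are $O(N^\eps)$ numbers $z$ with denominator $q$ such that $z^2+d_1$ and $z^2+d_2$ are squares.
\end{enumerate}
\end{lemma}

\begin{proof}
In the first case $z$ gives a point on the genus-$2$ curve $v^2=\prod(z^2+d_i)$. Its Jacobian is isogenous to the product of the Jacobians of $v^2=\prod(t+d_i)$ and $v^2=t\prod(t+d_i)$. These have all their $2$-torsion rational, so the rank is $O(\omega(2\prod d_i\prod_{i<j}(d_i-d_j)))$. A genus-$2$ curve over $\Q$ of rank $r$ has at most $O(1)^{1+r}$ rational points \cite{DGH}, which proves the claim.

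In the second case $z^2$ is the first coordinate of a rational point $P$ on $v^2=t(t+d_1)(t+d_2)$. We have $\den P=q$ and $h(z^2)\leq2\log(Nq^2)$. The rank is $O(\omega(2d_1d_2(d_1-d_2)))$, and Lemma \ref{lem:repulsion} applies.
\end{proof}

\subsection{Clusters whose denominator is a cube}

\begin{proposition}\label{prop:cluster}
A cluster with denominator $w^3$, where $w\geq N^{C_0}$, has $O(N^{3/7+\eps})$ elements.
\end{proposition}

Fix such a cluster $\cZ$. Let $z=m/w^3$ and $z'=m'/w^3$ be elements of $\pm\cZ$ with $z^2\neq z'^2$, so that $(m-m')(m+m')=(z^2-z'^2)w^6$. For a prime $p\mid w$, say that $z$ and $z'$ \emph{agree at $p$} if $m\equiv m'$ modulo $p$, or modulo $4$ when $p=2$. Exactly one of $\pm z'$ agrees with $z$ at $p$. If $z'$ does, then
\begin{equation}\label{eq:agree}
v_p(m+m')=v_p(2),\qquad v_p(m-m')=6v_p(w)+v_p(z^2-z'^2)-v_p(2).
\end{equation}
Let $w(z,z')$ be the product of the $p^{v_p(w)}$ over the primes at which $z$ and $z'$ agree. Then $D(z,z')=2(m-m')/w(z,z')^6$ is an integer, and
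\begin{equation}\label{eq:DD}
D(z,z')D(z,-z')=4(z^2-z'^2).
\end{equation}
By a \emph{triple} we mean $(z_1,z_2,z_3)\in(\pm\cZ)^3$ with distinct squares. We say that it has \emph{class} $k$ if $(z_1-z_2)(z_2-z_3)(z_3-z_1)\in k\,\Q^{\times3}$. Every triple has class $D(z_1,z_2)D(z_2,z_3)D(z_3,z_1)$, an integer of absolute value at most $64N^3$.

\begin{lemma}\label{lem:class}
For each integer $k$ with $0<|k|\leq64N^3$, there are $O(N^\eps)$ triples of class $k$.
\end{lemma}

\begin{proof}
Take such a triple and write $z_i=m_i/w^3$. Factor $w=w_0w_1w_2w_3$ into coprime parts, so that all three elements agree at the primes dividing $w_0$, and $z_i$ disagrees with the other two at the primes dividing $w_i$. By \eqref{eq:DD} we have $|m_i+m_j|\leq2N(w/w_0)^6$ for $i\neq j$. Therefore
\[
w_0^6\leq2|m_1-m_2|=2|(m_1+m_3)-(m_2+m_3)|\leq8N(w/w_0)^6,
\]
and $w_0\leq(8N)^{1/12}w^{1/2}$. Reordering a triple preserves its class, so we may assume that $w_2\geq(8N)^{-1/36}w^{1/6}$.

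Put $t=(z_1-z_2)/(z_3-z_1)$. Then $k^2t(1+t)$ is a cube, so $kt$ is the $y$-coordinate of a rational point $P$ on $E_k\colon y^2+ky=x^3$. For $p\mid w_2$, \eqref{eq:agree} gives $v_p(kt)\leq v_p(4k)-6v_p(w)$. Hence
\[
\gcd(\den P,w^2)\geq w_2^2/|4k|^{1/3}\geq w^{1/4}.
\]
Also $h(x(P))\leq4\log w+O(\log N)$. Descent by the $3$-isogeny with kernel generated by $(0,0)$ shows that $\rk E_k(\Q)\ll\omega(3k)$. By Lemma \ref{lem:repulsion} with $q=w^2$, there are $O(N^\eps)$ possible values of $t$.

It remains to show that each $t$ comes from $O(1)$ triples. Suppose that $(z_4,z_5,z_6)$ gives the same value, so that
\[
(z_1-z_2)(z_6-z_4)-(z_4-z_5)(z_3-z_1)=0 .
\]
Write $z_i=\pm\sqrt{z_1^2+n_i}$ with $n_i\in\Z\cap[-N,N]$. Replace $z_1^2$ by an indeterminate $U$, keeping the signs. The left-hand side becomes an element $\Phi$ of the domain $\Z[U,\sqrt{U+n_1},\dots,\sqrt{U+n_6}]$. If $\Phi\neq0$, its norm is a nonzero polynomial in $\Z[U]$ with coefficients bounded by $N^{O(1)}$. This polynomial vanishes at $z_1^2$, which has denominator $w^6$, and this is impossible for large $C_0$. So $\Phi=0$, and the two ratios are equal as algebraic functions of $U$. The automorphism changing the sign of $\sqrt{U+n_i}$ moves the first ratio exactly when $n_i\in\{n_1,n_2,n_3\}$, and likewise for the second. So the two triples coincide up to order and signs.
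\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:cluster}]
Let $r=\#\cZ\leq N+1$, which we may assume to be large. Call a pair $\{z,z'\}\subset\cZ$ \emph{unbalanced} if $|D(z,z')|$ or $|D(z,-z')|$ exceeds $(rN)^{1/2}$. Let $u$ be the number of unbalanced pairs.

For an unbalanced pair, \eqref{eq:DD} allows us to choose the sign of $z'$ so that $|D(z,z')|<4(N/r)^{1/2}$. Let $z''$ be any third element. By \eqref{eq:DD} again, the triples $(z,z',z'')$ and $(z,z',-z'')$ have integer classes whose product has absolute value at most $256N^3/r$. One of these classes is thus at most $16N^{3/2}r^{-1/2}$ in absolute value. Lemma \ref{lem:class} gives $u(r-2)\ll N^{3/2+\eps}r^{-1/2}$, that is,
\begin{equation}\label{eq:unbalanced}
u\ll N^{3/2+\eps}r^{-3/2}.
\end{equation}

Let $p$ be a prime with $r/8<p\leq r/4$. The relation $p\mid z^2-z'^2$ divides $\cZ$ into at most $p$ parts. So we can choose at least $(r-2p)/3\geq r/6$ disjoint three-element subsets, each contained in one part. Doing this for every $p$ gives $\gg r^2/\log r$ subsets, counted with multiplicity. A given pair lies in $O(\log N)$ of them. Hence $O(u\log N)$ of them contain an unbalanced pair.

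Consider one of the other subsets, with its prime $p$. The squares of the three numerators are congruent modulo $p$. Choose signs so that the numerators themselves are congruent. Then $p$ divides all three numbers $D(z_i,z_j)$. This is clear if $p\nmid w$, and it follows from \eqref{eq:agree} if $p\mid w$. The triple therefore has the integer class $D(z_1,z_2)D(z_2,z_3)D(z_3,z_1)/p^3\ll N^{3/2}r^{-3/2}$. By Lemma \ref{lem:class} there are $O(N^{3/2+\eps}r^{-3/2})$ such subsets.

Together with \eqref{eq:unbalanced}, this gives $r^2\ll N^{3/2+\eps}r^{-3/2}$, as required.
\end{proof}

\section{Counting large points}\label{sec:large}

\subsection{Levels, sizes and columns}\label{subsec:levels}

Let $b\in\sF_g$ have height less than $X$, where $X\geq2$. Let $P=(x,y,z)$ be an affine rational point of $C_b$, and put $R=(x,y)$. The denominator of $\mu_j(R)$ is $\den(R)^j$, so that of $z^2=\phi_b(R)$ is $\den(R)^n$. Since $n$ is odd, $\den(R)=w^2$ for a positive integer $w$, which we call the \emph{level} of $P$. Thus $R\in\mathcal S(A,B)$, and $x,y,z$ have denominators $w^4,w^6,w^n$. Define the \emph{size} of $P$, or of $R$, by
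\[
T(P)=w\lambda,\qquad\lambda=\max(1,|x|^{1/4}/X).
\]
If $\lambda$ exceeds a suitable constant, the leading terms in \eqref{eq:Fg} dominate, so that $|y|\asymp(\lambda X)^6$ and $|z|\asymp(\lambda X)^n$.

This section is devoted to the following tail estimate.

\begin{theorem}\label{thm:tail}
For $T\geq1$, the number of pairs $(b,P)$ as above with $T(P)>T$ is $O\bigl(X^{e+\eps}(T^{-n-1}+X^{-1/7})\bigr)$.
\end{theorem}

By a \emph{candidate} we mean a tuple $(A,B,R)$ with $|A|<X^8$, $|B|<X^{12}$ and $R\in\mathcal S(A,B)$. By Theorem \ref{thm:den} there are $O(X^{20+\eps})$ candidates. A \emph{column} consists of all pairs $(b,P)$ with a given candidate and given $c_2,\dots,c_{n-1}$. There are $O(X^W)$ columns above each candidate. Within a column $z^2-c_0$ is constant. So the values of $|z|$ form a cluster with denominator $w^n$, for $N=2X^{2n}$. We call the cardinality $r$ of this cluster the \emph{length} of the column. The column contains at most $2r$ pairs.

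Let $C_1$ be a sufficiently large constant depending on $g$. We treat the levels $w\leq X^{C_1}$ and $w>X^{C_1}$ separately.

\subsection{Points of polynomially bounded level}

Suppose that $w\leq X^{C_1}$. We claim that
\begin{equation}\label{eq:length}
r\ll X^\eps\bigl(1+(X/T(P))^n\bigr).
\end{equation}
The numerators in the cluster are prime to $w$ and have the same square modulo $w^{2n}$. They therefore lie in $O(2^{\omega(w)})$ classes modulo $w^{2n}$. Two elements of the cluster in the same class differ by at least $w^n$. On the other hand, any two distinct elements satisfy $|z-z'|\leq\min(N^{1/2},N/(z+z'))\ll(X/\lambda)^n$. This proves \eqref{eq:length}.

It follows that the points of size greater than $X$ contribute $O(X^{20+W+\eps})$, and $20+W=e+2-n\leq e-1$.

Next we count the candidates with size in $[T,2T)$, where $1\leq T\leq X$. There are $O(T)$ choices of $w$ and $O(T^4X^4)$ choices of the numerator $a$ of $x$. The numerator of $y$ is a square root of $a^3$ modulo $w^8$. Also $y^2-x^3\ll\lambda^4X^{12}$, which confines $|y|$ to an interval of length $O(X^6/\lambda^2)$. This leaves $O(X^{6+\eps}/T^2)$ choices of $y$. Now $Ax+B$ is known. This determines $A$ modulo $w^4$ and confines it to an interval of length $O(X^8/\lambda^4)$, leaving $O(X^8/T^4)$ choices of $(A,B)$. In total there are $O(X^{18+\eps}/T)$ such candidates.

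By \eqref{eq:length}, they contribute $O(X^{e+\eps}T^{-n-1})$ pairs. Summing over dyadic ranges proves the bound of Theorem \ref{thm:tail} for the points with $w\leq X^{C_1}$.

\subsection{Points of very large level}

It remains to show that the points with $w>X^{C_1}$ contribute $O(X^{e-1/7+\eps})$. We use the following observation.
\begin{quote}
$(*)$ Rational numbers whose denominators are distinct powers of $w$ satisfy no nontrivial linear relation with integer coefficients of absolute value less than $w$.
\end{quote}
Indeed, among the terms that occur in such a relation, the one with the largest denominator has a coefficient divisible by $w$.

\medskip
\emph{The case $g\geq4$.} Fix a candidate. By $(*)$ the value $z^2=\phi_b(R)$ determines $\phi_b$, so different columns have disjoint clusters. An ordered choice of three distinct elements of a cluster is determined by the first element and two differences of squares. By Lemma \ref{lem:patterns}(2),
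\[
\sum r(r-1)(r-2)\ll N^{2+\eps},
\]
where the sum is over the $O(X^W)$ columns above the candidate. H\"older's inequality gives $\sum r\ll X^W+X^{(2W+4n)/3+\eps}$. We multiply by the number of candidates. Since $n\geq5$, we have
\[
e-\Bigl(20+\frac{2W+4n}{3}\Bigr)=\frac{n^2-4n-4}{3}\geq\frac13,
\]
and the total is $O(X^{e-1/3+\eps})$.

\medskip
\emph{The case $g=3$.} Here $\phi_b=y+c_2x+c_0$, $W=2$, $N=2X^6$ and $e=23$.

\begin{lemma}\label{lem:two}
Let $z$ and $z'$ belong to the clusters of two different columns above the same candidate, of level $w>X^{C_1}$. Then $(z,z')$ determines the candidate and both columns.
\end{lemma}

\begin{proof}
Let $(c_2,c_0)$ and $(c_2',c_0')$ be the corresponding coefficients. Put $U=z^2$ and $V=z^2-z'^2$. Then $V=\alpha x+\beta$, where $\alpha=c_2-c_2'\neq0$ and $\beta=c_0-c_0'$. Substituting $x=(V-\beta)/\alpha$ in
\[
(U-c_2x-c_0)^2=x^3+Ax+B
\]
gives an equation expressing $U^2$ in terms of $1,V,U,V^2,UV,V^3$. Its coefficients are rational numbers whose numerators and denominators are at most $X^{O(1)}$.

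Suppose that a second set of data gives the same $(z,z')$. Subtracting the two equations, we obtain a linear relation among $1,x,U,x^2,xU,x^3$ with coefficients of the same kind. These numbers have denominators $1,w^4,w^6,w^8,w^{10},w^{12}$. By $(*)$ the two equations coincide. Finally, the coefficients of $V^3,UV,V^2,U,V,1$ successively determine $\alpha,c_2,\beta,c_0,A,B$, and hence also $c_2'$ and $R$.
\end{proof}

The columns of length at most $3$ contribute $O(X^{22+\eps})$. Let $\rho\geq4$ be a power of $2$; only $O(\log X)$ values are relevant. For each candidate of level greater than $X^{C_1}$, let $M$ be the number of columns above it with length in $[\rho,2\rho)$. By Proposition \ref{prop:cluster}, the candidates with $M=1$ contribute
\[
\ll X^{20+\eps}N^{3/7}\ll X^{23-3/7+\eps}.
\]

From now on sums run over the candidates with $M\geq2$. Consider all ways of choosing a candidate, an ordered pair of these columns, four distinct elements $z,z_1,z_2,z_3$ of the first cluster and three distinct elements $z',z_1',z_2'$ of the second. There are $O(N^5)$ possibilities for the five integers $z_i^2-z^2$ and $z_i'^2-z'^2$. Given them, Lemma \ref{lem:patterns}(1) leaves $O(N^\eps)$ values of $z$. The value of $z$ fixes the level, so Lemma \ref{lem:patterns}(2) leaves $O(N^\eps)$ values of $z'$. Everything else is then determined, by Lemma \ref{lem:two}. Therefore
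\[
\rho^7\sum M^2\ll X^{30+\eps}.
\]
We also have $\sum M\ll X^{22+\eps}$, and $(\sum M)^2\ll X^{20+\eps}\sum M^2$ by the Cauchy--Schwarz inequality. Hence
\[
\Bigl(\rho\sum M\Bigr)^7\ll X^{20+\eps}\cdot\rho^7\sum M^2\cdot\Bigl(\sum M\Bigr)^5\ll X^{160+\eps}.
\]
Since $160/7=23-1/7$, the proof of Theorem \ref{thm:tail} is complete. \qed

\subsection{The family $\sE$}\label{subsec:transfer}

Comparing valuations in \eqref{eq:F4} shows that the coordinates $x,y$ of a rational point have denominators $w^4,w^3$ for some positive integer $w$. We call $w$ the level and define the size by the formula of \S\ref{subsec:levels}. The map
\[
(x,y)\longmapsto\Bigl(6^4\bigl(x+\tfrac1{12}p_2^2\bigr),\ 6^6\bigl(y^2+\tfrac12(p_2x+p_6)\bigr),\ 6^3y\Bigr)
\]
identifies $C_b$ with a curve of the family $\sF_3$, having $c_2=-18p_2$ and $c_0=1944p_2^3-23328p_6$. The resulting map $\sE\to\sF_3$ is injective. It changes heights and sizes by bounded factors. So Theorem \ref{thm:tail} also holds for $\sE$, with $n=3$ and $e=23$.

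\section{Counting small points}\label{sec:small}

In this section the family is either $\sF_g$ or $\sE$. In the second case we put $n=3$ and $e=23$. We write $\gamma$ for the constant in the main term of Theorem \ref{thm:B} or Theorem \ref{thm:A} respectively.

\subsection{The main term}

\begin{proposition}\label{prop:small}
Let $T_0=X^{1/(7n+7)}$. The number of pairs $(b,P)$ with $\Ht(b)<X$ and $T(P)\leq T_0$ is $\gamma X^e+O(X^{e-1/7})$.
\end{proposition}

\begin{proof}
The total space of the affine curves, including the singular ones, is an affine space. Its coordinates are $(x,y,z,A,c_2,\dots,c_{n-1})$, of weights $4,6,n,8,2n-4,\dots,2$, or $(x,y,p_2,p_6,p_8)$, of weights $4,3,2,6,8$. In both cases the weights are at least $2$ and have sum $e$.

\emph{The real volume.} Let $\cR$ be the region $\Ht(b)<1$, and for $\lambda\geq1$ let $\cR_\lambda$ be the part of it with $|x|\leq\lambda^4$. The semialgebraic set $\cR_\lambda$ lies in a box with sides at least $1$ and volume $O(\lambda^{10+n})$. Fix a large value of $|x|$ and the coordinates that come from $b$. In the case of $\sF_g$, the coordinate $y$ is confined to a set of measure $O(|x|^{-3/2})$, and then $z$ to a set of measure $O(|x|^{-n/4})$. In the case of $\sE$, the coordinate $y$ is confined to a set of measure $O(|x|^{-9/4})$. So the nonempty open set $\cR$ has finite volume, and
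\begin{equation}\label{eq:vol}
\vol\cR_\lambda=\vol\cR+O(\lambda^{-n-2}).
\end{equation}

\emph{The local densities.} Fix the level $w$. For $\sF_g$, write $(x,y,z)=(a/w^4,u/w^6,m/w^n)$ with $a,u,m$ prime to $w$. The integrality of $B$ and $c_0$ amounts to one congruence modulo $w^{12}$ and one modulo $w^{2n}$. Modulo a prime $p\mid w$ they become $u^2=a^3$ and $m^2=a^{(n-3)/2}u$. In $\mathbb G_m^3$ these equations cut out the subtorus $(t^4,t^6,t^n)$, which has $p-1$ points. They do so transversally in every characteristic, since the $2\times2$ minors of their exponent matrix are $n,6,4$ up to sign. By Hensel's lemma, the admissible $(a,u,m)$ have density $\varphi(w)w^{-13-2n}$, whatever the other coordinates are. So the admissible points have density $\varphi(w)w^{-n-3}$ per unit volume of the total space.

For $\sE$, write $(x,y)=(a/w^4,m/w^3)$. There is one congruence modulo $w^{12}$, and it reduces to $m^4=a^3$. The same argument gives density $\varphi(w)w^{-6}$ per unit volume, which agrees with the previous formula.

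\emph{The count.} Let $w\leq T_0$ and $\lambda=T_0/w$. Divide each coordinate by $X$ raised to its weight. We must then count the admissible points in $\cR_\lambda$. They form a union of translates of a rectangular lattice whose spacings are at most $w^{12+2n}/X^2\leq1$. Apply Davenport's lemma \cite{Dav} to each translate. Since $\lambda^{10+n}w^{12+2n}\leq T_0^{12+2n}\leq X$, the number of admissible points is
\[
X^e\,\frac{\varphi(w)}{w^{n+3}}\bigl(\vol\cR_\lambda+O(X^{-1})\bigr).
\]
Sum over $w\leq T_0$, using \eqref{eq:vol} and $\sum_{w\geq1}\varphi(w)w^{-n-3}=\zeta(n+2)/\zeta(n+3)$. The result is $\gamma X^e+O(X^eT_0^{-n-1})$, and $T_0^{n+1}=X^{1/7}$.

It remains to remove the points on singular curves. They lie on a fixed hypersurface of the total space. For each $w$ we are counting in a product set with $O(X^eT_0^{10+n})$ elements, in which each coordinate takes $\gg X^2$ values. So the hypersurface contains $O(X^{e-2}T_0^{11+n})=O(X^{e-1})$ of our points in all.
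\end{proof}

\subsection{Curves with several small points}

Let $\tau$ denote the bielliptic involution of $C_b$.

\begin{lemma}\label{lem:several}
Let $1\leq T\leq X$. Consider the pairs $(b,P)$ with $\Ht(b)<X$ and $T(P)\leq T$ such that either $P=\tau P$, or $C_b$ has an affine rational point $P'\neq P,\tau P$ of size at most $T$. Their number is $O(X^{e-2+\eps}T^{O(1)})$.
\end{lemma}

\begin{proof}
By \S\ref{subsec:transfer} it suffices to treat $\sF_g$. We suppress factors $X^\eps T^{O(1)}$, so that a coordinate of weight $i$ takes $O(X^i)$ values. If $P=\tau P$, then $z=0$, and this gives $O(X^{e-n})$ pairs. Otherwise write $P'=(x',y',z')$, so that $(x',y')\neq(x,y)$.

Suppose that $x'\neq x$. Then $x,y,x',y'$ determine $A$ and $B$, and
\[
y^2-y'^2=(x-x')(x^2+xx'+x'^2+A).
\]
If $y^2\neq y'^2$, we choose $x,y,y'$ in $O(X^{16})$ ways. After clearing denominators, the divisor bound controls the number of $x'$. If $y^2=y'^2$, we choose $x,x',y$ in $O(X^{14})$ ways. In both cases $z,c_2,\dots,c_{n-1}$ contribute a factor $X^{n+W}$, for a total of $O(X^{e-2})$.

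Suppose that $x'=x$, so that $y'=-y\neq0$. Write $\phi_b=f(x)y+f_1(x)$, where $f$ is monic. Then $z^2-z'^2=2yf(x)$. If $f(x)\neq0$, the divisor bound controls $z$ in terms of the other coordinates, which gives $O(X^{e-n})$ pairs. If $f(x)=0$, the other coordinates leave $O(1)$ values of $x$, which gives $O(X^{e-4})$ pairs.
\end{proof}

\section{Proof of the main theorems}\label{sec:main}

\begin{proof}[Proof of Theorems \ref{thm:A} and \ref{thm:B}]
The sum in question is the number of pairs $(b,P)$ with $\Ht(b)<X$ and $P$ an affine rational point of $C_b$. By Proposition \ref{prop:small}, those of size at most $T_0=X^{1/(7n+7)}$ number $\gamma X^e+O(X^{e-1/7})$. By Theorem \ref{thm:tail} and \S\ref{subsec:transfer}, the others number $O(X^{e-1/7+\eps})$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:C}]
Let $T$ be a sufficiently small fixed power of $X$. Call a pair $(b,P)$ exceptional if $T(P)>T$ or if it is counted in Lemma \ref{lem:several}. By that lemma and Theorem \ref{thm:tail}, there are $O(X^{e-\delta})$ exceptional pairs for some $0<\delta<1/7$.

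On any curve, the affine rational points that are not exceptional form either the empty set or a single orbit $\{P,\tau P\}$ with two elements. The curves with an exceptional point therefore carry $O(X^{e-\delta})$ points altogether. Every other curve has exactly one or exactly three rational points. The theorem now follows from Theorems \ref{thm:A} and \ref{thm:B}.
\end{proof}

\end{document}
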